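\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill\rule{4pt}{5pt}\bigskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}

\title{Nonlinear thermoelasticity as the hydrodynamic limit of the Vlasov--Boltzmann equation in a crystalline phase}
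\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the equations of an elastic solid from the hard sphere Boltzmann equation with a smooth, finite range mean-field force. Let $\eps$ be the ratio of the lattice spacing to the macroscopic length. We prove that every smooth solution of three-dimensional adiabatic nonlinear thermoelasticity with values in a phonon-stable crystalline phase is approximated by nonnegative solutions of the kinetic equation, with a uniform $O(\eps)$ error. The deformation need not be small. The kinetic data are well prepared, and the collision rate is any fixed number above a threshold independent of $\eps$. Stable face-centered cubic phases are shown to exist for explicit radial potentials. The proof combines a two-scale Hilbert expansion with an energy estimate for the displacement of the lattice, a slow variable which obeys no conservation law of the kinetic equation.
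\end{abstract}

\section{Introduction}

This paper deals with the passage from kinetic theory to the mechanics of solids. For gases, the corresponding passage is classical. The compressible Euler equations were obtained from the Boltzmann equation by Nishida \cite{Nishida} and Caflisch \cite{Caflisch}, and self-consistent forces were included in Refs.~\cite{BELM,GuoJang}. In these works the gas is locally close to a spatially uniform Maxwellian, and the limit is a fluid.

The Boltzmann equation with a mean-field force and its Enskog variant are standard kinetic models of phase change (see e.g.\ Refs.~\cite{Grmela,EGM,Benilov}). The equilibria of the former are Maxwellians whose density solves the equation used by Kirkwood and Monroe \cite{KM} in their theory of melting. At low temperature this density can be periodic, as in the cluster crystals of soft matter physics \cite{Likos}. Such a state is expected to move as a solid. It has eight slow fields for only five conservation laws, the three others giving the position of the lattice \cite{MPP}.

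The macroscopic equations of a crystal have been derived on physical grounds in several ways (see Ref.~\cite{KDEP} for the Enskog equation, Refs.~\cite{SE,WF} for linear response and Refs.~\cite{GM,Haussmann} for large deformations). These derivations are formal. The rigorous derivations of elastodynamics known to us start from atoms which are labelled by the sites of a given lattice, either at zero temperature \cite{EMing,BLL,OT} or along a chain with conservative noise \cite{BEO}. In a kinetic equation the particles carry no label and travel from cell to cell, and the lattice is created by the solution itself. We know of no hydrodynamic limit theorem in this situation.

Our aim is to prove one, in three dimensions, for large deformations and variable temperature, on any time interval where the macroscopic solution is smooth and stays in a stable phase. The approximate solution is a modulated periodic state in the sense of Whitham \cite{Whitham}. The main difficulty is its stability. The second variation of the entropy, which controls the error in the fluid case, degenerates along translations of the lattice. We absorb these into an unknown displacement, a device which comes from the stability theory of periodic waves \cite{DSSS,JNRZ}, and we build an energy in which only the gradient of this displacement appears. Large velocities are handled by a splitting of the type introduced in Ref.~\cite{Caflisch}.

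\section{Setting of the problem and main result}

The distribution function $f(t,x,v)$, with $x,v\in\R^3$, solves
\begin{equation}
\partial_t f+v\cdot\nabla f-\nabla V_f\cdot\nabla_v f=\kappa\,Q(f,f),\qquad V_f=W*\rho_f,\quad \rho_f=\int f\,dv .
\label{VB}
\end{equation}
The potential $W\in C_c^\infty(\R^3)$ is radial, $\kappa>0$ is the collision rate, and
$$Q(f,g)=\int_{\R^3\times{\mathbb S}^2}|(v-v_*)\cdot\omega|\,\big(f(v_*')g(v')-f(v_*)g(v)\big)\,d\omega\,dv_*,$$
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$.

\medskip
\noindent{\bf Notation:} Unless another variable is indicated, $\nabla$ and $\dv$ act on $x$. Repeated indices are summed, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$, and $\langle v\rangle=(1+|v|^2)^{1/2}$. We write $\beta=1/T$, $\T^3=\R^3/\Z^3$ and $M_{u,T}=(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$. Convolutions are taken over $\R^3$.

\medskip
The function $\rho(x)M_{0,T}(v)$ is a stationary solution of (\ref{VB}) if
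\begin{equation}
T\log\rho+W*\rho=\mbox{constant}.
\label{KM}
\end{equation}
A matrix $F$ with $\det F>0$ defines a lattice $F\Z^3$, a cell $\Omega_F=F[-\frac12,\frac12)^3$ and a dual cell $\Omega_F^*=F^{-\top}[-\pi,\pi]^3$. A function $\sigma$ is $k$-quasi-periodic if $e^{-ik\cdot x}\sigma$ is $F\Z^3$-periodic. On such functions, the Hessian of the free energy at a periodic solution $\rho$ of (\ref{KM}) is $T\cH_k$, where
$$\cH_k(\sigma)=\int_{\Omega_F}\Big(\frac{|\sigma|^2}{\rho}+\beta\,\bar\sigma\,W*\sigma\Big)dx .$$

\begin{definition}
A stable crystalline phase is a family of positive $F\Z^3$-periodic solutions $\rho_z$ of (\ref{KM}), of mass $m$ per cell, indexed by $z=(F,m,T)$ in an open set ${\mathcal O}$, such that $P(z;y)=\rho_z(Fy)$ is smooth on ${\mathcal O}\times\T^3$ and:

\noindent (S1) the three functions $\partial_j\rho_z$ form a basis of the null-space of $\cH_0$;

\noindent (S2) $\cH_k(\sigma)\ge c|k|^2\|\sigma\|^2_{L^2(\Omega_F)}$ for all $k\in\Omega_F^*$, with $c>0$ locally uniform in $z$.
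\end{definition}

This is the usual phonon stability condition. The free energy and the entropy per cell are
$$\Psi(z)=\int_{\Omega_F}\Big(T\rho_z\log\frac{\rho_z}{(2\pi T)^{3/2}}+\frac12\rho_z\,W*\rho_z\Big)dx,\qquad \eta=-\partial_T\Psi .$$

The macroscopic variables are $\tau=\eps t$ and $X=\eps x$, and $X$ lies in a torus $\T=\R^3/F_*\Z^3$. A {\em motion} is a triple $Z=(\chi,m,T)$ of functions of $\tau\in[0,\tau_*]$ and $Y\in\R^3$, such that $\chi-F_*Y$, $m$ and $T$ are $\Z^3$-periodic and $z=(\nabla_Y\chi,m,T)\in{\mathcal O}$. Then $\chi(\tau,\cdot)$ is a diffeomorphism, whose inverse we call $\Phi(\tau,\cdot)$. We set $F=\nabla_Y\chi$ and $u=\partial_\tau\chi$, and we also regard $z$ and $u$ as functions of $(\tau,X)$ through $Y=\Phi(\tau,X)$. The equations of adiabatic thermoelasticity are
\begin{equation}
\partial_\tau m=0,\qquad \partial_\tau(m\,\partial_\tau\chi)=\dv_Y\big(\partial_F\Psi(z)\big),\qquad \partial_\tau\,\eta(z)=0 ,
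\label{TE}
\end{equation}
with derivatives taken at fixed $Y$. Finally, we take $1/\eps\in{\mathbb N}$ and solve (\ref{VB}) for $x\in\T_\eps=\eps^{-1}\T$. Our main result is the following.

\begin{theorem}
Let a stable crystalline phase and a compact set ${\mathcal Z}\subset{\mathcal O}\times\R^3$ be given. There is $\kappa_0>0$ with the following property. Let $\kappa\ge\kappa_0$, and let $Z$ be a smooth motion solving (\ref{TE}) on $[0,\tau_*]$ with $(z,u)\in{\mathcal Z}$. Then there are $C,c>0$ and $\Phi_1\in C^1([0,\tau_*]\times\T;\R^3)$, with $\Phi_1(0)=0$, such that for all small $\eps$, equation (\ref{VB}) has a nonnegative classical solution $f^\eps$ on $[0,\tau_*/\eps]\times\T_\eps\times\R^3$ satisfying
\begin{equation}
\Big|f^\eps\Big(\frac\tau\eps,\frac X\eps,v\Big)-P\Big(z;\frac\Phi\eps+\Phi_1\Big)M_{u,T}(v)\Big|\le C\,\eps\,e^{-c|v|^2}.
\label{main}
\end{equation}
Here $z,u,\Phi,\Phi_1$ are evaluated at $(\tau,X)$. In particular, the densities $\rho_{f^\eps}$, $\int vf^\eps dv$ and $\frac12\int(|v|^2+V_{f^\eps})f^\eps dv$, as functions of $(\tau,X)$, converge weakly to
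$$\frac{m}{\det F},\qquad \frac{mu}{\det F},\qquad \frac{\frac12m|u|^2+\Psi+T\eta}{\det F}.$$
\label{thm}
\end{theorem}

The hypothesis of the theorem can be met:

\begin{proposition}
Let $W(x)=w(|x|)$, where $w\ge0$ is smooth and supported in $[0,\sqrt2)$, $w(r)=1+r^2$ on $[0,\frac34]$, $w(1)=0$ and $w''(1)>0$. Let the columns of $F_0$ be the edges at one vertex of a regular tetrahedron of side $1$, so that $F_0\Z^3$ is face-centered cubic. For each $m_0>0$ there are a neighbourhood ${\mathcal U}$ of $(F_0,m_0)$, a number $T_0>0$ and a stable crystalline phase on ${\mathcal U}\times(0,T_0)$.
\label{prop_ex}
\end{proposition}

Estimate (\ref{main}) resolves every cell of the lattice, which is why the $O(\eps)$ correction $\Phi_1$ of the deformation appears in it. We shall see that $\Psi$ is strongly elliptic. Hence (\ref{TE}) has a local smooth solution for all smooth data in the phase \cite{HKM}, and its three acoustic speeds are positive. The limit thus carries shear waves, which no Euler system does. The condition $\kappa\ge\kappa_0$ asks that the mean free path be a small but fixed fraction of the lattice spacing. Neither the phase nor system (\ref{TE}) depends on $\kappa$.

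The proof is arranged as follows. Section \ref{sec_cryst} studies the crystalline states and proves Proposition \ref{prop_ex}. Section \ref{sec_lin} gives the properties of the linearized kinetic operator. The expansion is carried out in section \ref{sec_exp}, and its remainder is estimated in section \ref{sec_rem}.

\section{Properties of the crystalline states}
\label{sec_cryst}

In this section, constants are locally uniform in $z$.

\subsection{The Hessian and the displacement}

Let $\rho(x)$ and $\beta(x)$ be positive functions on $\R^3$ or on a torus, and let $V=W*\rho$. For a vector field $\phi$, we write $\delta\phi=\phi(x')-\phi(x)$ and
$$U_\phi(x)=\int\nabla W(x-x')\cdot\delta\phi\;\rho(x')\,dx',\qquad\mbox{so that}\quad W*\dv(\rho\phi)=\phi\cdot\nabla V+U_\phi .$$
We note that $\|U_\phi\|_{H^1}\le C\|\nabla\phi\|$ if $\rho$ is bounded. For $r\in L^2$ and $\phi\in H^2$, we define $\cH(r,\phi)=\int r^2/\rho+\cW(r,\phi)$, with
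\begin{eqnarray}
\cW(r,\phi)&=&\int\big(\beta\,r\,W*r+2r(\dv\phi+\beta U_\phi)+\rho\,\partial_i\phi_j\,\partial_j\phi_i\big)dx\nonumber\\
&&+\frac12\iint\beta(x)\,\nabla^2W(x-x')[\delta\phi,\delta\phi]\,\rho(x)\rho(x')\,dx'dx .
\label{W}
\end{eqnarray}
The polar forms are denoted by the same letters. The field $\phi$ enters only through $\nabla\phi$ and $\delta\phi$. When $\rho=\rho_z$, the Hermitian version for quasi-periodic functions, with $x\in\Omega_F$ and $x'\in\R^3$, is denoted by $\cH_k(r,\phi)$.

\begin{lemma}
Let $\rho^{\pm1}$, $\beta$ and $\nabla\rho$ be bounded, and $|\nabla\beta|+|\nabla\rho+\beta\rho\nabla V|\le\eps$. Then
$$\big|\cH\big((r,\phi),(-\dv(\rho\psi),\psi)\big)\big|\le C\eps\,(\|r\|+\|\nabla\phi\|)\,\|\psi\|_{H^1}.$$
In particular, for $\rho=\rho_z$ and $\beta=1/T$, we have $\cH(r,\phi)=\cH(r+\dv(\rho\phi),0)$ and $\cH_k(r,\phi)=\cH_k(r+\dv(\rho\phi))$.
\label{lem_inv}
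\end{lemma}

\pf Differentiating $\beta$, or replacing $\beta(x)$ by $\beta(x')$, produces an error of the stated size. So we compute as if $\beta$ were constant. The terms containing $r$ are
$$\int r\Big(-\frac{\dv(\rho\psi)}{\rho}-\beta W*\dv(\rho\psi)+\dv\psi+\beta U_\psi\Big)=-\int r\,\psi\cdot\Big(\frac{\nabla\rho}\rho+\beta\nabla V\Big).$$
Let $I=\beta\iint\nabla^2W(x-x')[\delta\phi,\psi(x)]\rho(x)\rho(x')$. There are three terms containing $\phi$. Integrations by parts give
\begin{eqnarray*}
-\int\dv(\rho\psi)(\dv\phi+\beta U_\phi)&=&\int\rho\,\psi\cdot\nabla\dv\phi+I-\int\beta\rho\,\psi_i\,\partial_i\phi_j\,\partial_jV,\\
\int\rho\,\partial_i\phi_j\,\partial_j\psi_i&=&-\int\rho\,\psi\cdot\nabla\dv\phi-\int\psi_i\,\partial_i\phi_j\,\partial_j\rho .
\end{eqnarray*}
The third one, $\frac\beta2\iint\nabla^2W[\delta\phi,\delta\psi]\rho(x)\rho(x')$, equals $-I$ by exchange of $x$ and $x'$. The sum is $-\int\psi_i\partial_i\phi_j(\partial_j\rho+\beta\rho\,\partial_jV)$, and the estimate follows. For $\rho=\rho_z$ we may take $\eps=0$, by (\ref{KM}), and the computation is the same on a cell. \qed

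To fix the splitting of a perturbation into $r$ and $\dv(\rho\phi)$, we introduce
$$[\phi,\xi]=(\nabla\phi,\nabla\xi)+(\nabla^2\phi,\nabla^2\xi),\qquad n(r,\phi)^2=\|r\|^2+[\phi,\phi],$$
$$\fa(\phi,\xi)=(\dv(\rho\phi),\dv(\rho\xi))+[\phi,\xi],\qquad \fm(r,\phi;\xi)=(r,\dv(\rho\xi))-[\phi,\xi].$$

\begin{lemma}
For $\rho=\rho_z$ on $\R^3$, we have $\fa(\xi,\xi)\ge c\|\xi\|^2_{H^2}$ and
\begin{equation}
n(r,\phi)^2\le C\,\cH(r,\phi)+C\,\|\fm(r,\phi;\cdot)\|^2_{H^{-2}} .
\label{coer0}
\end{equation}
\label{lem_coer0}
\end{lemma}

\pf On a ball $B$ of fixed radius containing a cell, Poincar\'e's inequality and the independence of the $\partial_j\rho$ give
\begin{equation}
\|\xi\|_{L^2(B)}\le C\big(\|\xi\cdot\nabla\rho\|_{L^2(B)}+\|\nabla\xi\|_{L^2(B)}\big).
\label{poinc}
\end{equation}
This proves the first claim.

Let $\sigma=r+\dv(\rho\phi)$ and let $\sigma_k$ be its Bloch components. By Lemma \ref{lem_inv}, $\cH(r,\phi)$ is the average of $\cH_k(\sigma_k)$ over $\Omega_F^*$. For $|k|\ge k_0$, (S2) gives $\|\sigma_k\|^2\le C\cH_k(\sigma_k)$. For $|k|<k_0$, we write
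$$\sigma_k=e^{ik\cdot x}q+\dv(\rho\,b\,e^{ik\cdot x}),\qquad b\in{\mathbb C}^3,$$
with $q$ periodic and orthogonal to the $\partial_j\rho$. Since $\rho$ is orthogonal to the $\partial_j\rho$, this determines $b$, and $|b|\le C\|\sigma_k\|$. The form $\cH_0$ is a compact perturbation of a coercive form, so $\cH_0(q)\ge c\|q\|^2$ by (S1) and (S2). For $k_0$ small, Lemma \ref{lem_inv} then gives
$$\cH_k(\sigma_k)=\cH_k(e^{ik\cdot x}q,\,be^{ik\cdot x})\ge c\|q\|^2-C|k|^2|b|^2 .$$
Moreover $|k|^2|b|^2\le C\cH_k(\sigma_k)$ by (S2). Integrating in $k$ and taking real parts, we obtain $\sigma=\tilde r+\dv(\rho\tilde\phi)$ with $\tilde\phi\in H^2$ and $n(\tilde r,\tilde\phi)^2\le C\cH(r,\phi)$.

Now $\xi=\tilde\phi-\phi$ satisfies $\dv(\rho\xi)=r-\tilde r$. Hence $\fa(\xi,\xi)=\fm(r,\phi;\xi)-\fm(\tilde r,\tilde\phi;\xi)$, and
$$\|\xi\|_{H^2}\le C\|\fm(r,\phi;\cdot)\|_{H^{-2}}+Cn(\tilde r,\tilde\phi).$$
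Since $n(r,\phi)\le n(\tilde r,\tilde\phi)+C\|\xi\|_{H^2}$, (\ref{coer0}) follows. \qed

\subsection{Coefficients of the elastic model}

We set $\bar\rho=m/\det F$ and $A=F^{-1}$, and denote the Cauchy stress by $\Sigma=(\det F)^{-1}\partial_F\Psi\,F^\top$.

\begin{lemma}
(i) We have $\eta=-\int_{\Omega_F}\int f_z\log f_z\,dv\,dx$ with $f_z=\rho_zM_{0,T}$, and
\begin{equation}
\Sigma=-\bar\rho\,T\,{\rm Id}+\frac12\int_{\R^3}\nabla W(\xi)\otimes\xi\int_{\T^3}P(z;y)P(z;y-A\xi)\,dy\,d\xi .
\label{stress}
\end{equation}
(ii) We have $\partial_T\eta>0$ and $\partial_F^2\Psi[b\otimes e,b\otimes e]\ge c|b|^2|e|^2$ for $b,e\in\R^3$.
\label{lem_coef}
\end{lemma}

\pf With $p=(\det F)P$, which has mass $m$ on $\T^3$, $\Psi$ is the value of
$$T\int_{\T^3}p\log p-Tm\log\big((2\pi T)^{3/2}\det F\big)+\frac12\int_{\T^3}\int_{\R^3}W(F(y-y'))\,p(y)p(y')\,dy'dy .$$
By (\ref{KM}), this expression is stationary in $p$ at fixed mass. So $\partial_T\Psi$ and $\partial_F\Psi$ can be computed at fixed $p$, which gives (i). Differentiating the stationarity condition in $T$, we find $\partial_T^2\Psi=-3m/2T-T\cH_0(\partial_T\rho_z)<0$.

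Next, let $\Gamma=b\otimes e$ and differentiate twice along the path $({\rm Id}+s\Gamma)F$. Let $r(x)=\partial_sp(Ax)/\det F$ at $s=0$. The term containing $\partial_s^2p$ vanishes by stationarity, and $r$ has mean zero. Comparing the other terms with (\ref{W}), we get
$$\partial_F^2\Psi[\Gamma F,\Gamma F]=T\,\cH(r,-\Gamma x),$$
where $x$ is integrated over one cell. The right-hand side is the limit as $\lambda\to0$ of
$$T\,\cH_{\lambda e}\big(re^{i\lambda e\cdot x},\,i\lambda^{-1}be^{i\lambda e\cdot x}\big).$$
By Lemma \ref{lem_inv} and (S2), this limit is at least $c|e|^2\|b\cdot\nabla\rho_z\|^2_{L^2(\Omega_F)}$. We conclude by (S1), since $\Gamma F=b\otimes F^\top e$. \qed

\subsection{Existence of stable phases}

We first give a criterion at zero temperature. Let $W_F(y)=\sum_{l\in\Z^3}W(F(y-l))$. For $\alpha\in{\mathbb C}$ and $b\in{\mathbb C}^3$, let
\begin{eqnarray*}
{\mathcal B}_k(\alpha,b)&=&\sum_{\ell\in F\Z^3}\Big(|\alpha|^2W(\ell)e^{ik\cdot\ell}-2\,{\rm Re}\big(\bar\alpha\,\nabla W(\ell)\cdot b\,(e^{ik\cdot\ell}-1)\big)\\
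&&\hspace{2cm}+\frac12\nabla^2W(\ell)[b,\bar b]\,|e^{ik\cdot\ell}-1|^2\Big).
\end{eqnarray*}

\begin{lemma}
Assume that, for $F=F_0$, the function $W_F$ attains its minimum on $\T^3$ only at $0$, with a nondegenerate Hessian, and that ${\mathcal B}_k(\alpha,b)\ge c(|\alpha|^2+|k|^2|b|^2)$ on $\Omega_F^*$. Then the conclusion of Proposition \ref{prop_ex} holds.
\label{lem_lowT}
\end{lemma}

\pf (i) {\em Existence.} Consider a small closed ball centered at $m_0W_{F_0}$ in the space of even $C^2$ functions on $\T^3$. Each $V$ in this ball satisfies $c|y|^2\le V(y)-V(0)\le C|y|^2$ on $[-\frac12,\frac12]^3$. Hence the probability measure $\pi_V$ proportional to $e^{-V/T}dy$ satisfies $\int|y|^j d\pi_V\le C_jT^{j/2}$. The map $J(V)=mW_F*\pi_V$ (convolution on $\T^3$) therefore sends the ball into itself when $(F,m)$ is close to $(F_0,m_0)$ and $T$ is small. Its differential in the direction $\dot V$ is $-\frac mT{\rm Cov}_{\pi_V}(W_F(y-\cdot),\dot V)$. By evenness, this equals
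$$-\frac mT\,{\rm Cov}_{\pi_V}\Big(\frac{W_F(y-\cdot)+W_F(y+\cdot)}2-W_F(y),\ \dot V-\dot V(0)\Big).$$
Both entries vanish to second order at the origin, and so do the $y$-derivatives of the first one. So the differential has norm $O(T)$, and $J$ is a contraction. Its fixed point is smooth in $(z,y)$, by the implicit function theorem and the equation $V=J(V)$. Taking $p\,dy=m\pi_V$, we get a solution $\rho=\rho_z$ of (\ref{KM}). It satisfies $\int_{\Omega_F}|x|^j\rho\le C_jT^{j/2}$ and tends to $0$ on $\partial\Omega_F$ as $T\to0$.

(ii) {\em Stability.} Here the constants do not depend on $T$. The bound on ${\mathcal B}_k$ persists for $F$ near $F_0$: at fixed $F^\top k$, each of its finitely many terms changes by at most $C|F-F_0|(|\alpha|^2+|k|^2|b|^2)$.

For $\phi=be^{ik\cdot x}$, an integration by parts gives $\int_{\Omega_F}x\,\dv(\rho\phi)=-mb+o(1)|b|$ as $T\to0$, uniformly in $k$. In particular the $\partial_j\rho$ are independent. Also, any $k$-quasi-periodic $\sigma$ can be written $r+\dv(\rho\phi)$ with $\int_{\Omega_F}x\,r=0$. Put $\alpha=\int_{\Omega_F}r$ and $S^2=T\int_{\Omega_F}|r|^2/\rho$. Taylor's formula and the Cauchy--Schwarz inequality give
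$$\Big|\int_{\Omega_F}r\zeta-\alpha\zeta(0)\Big|\le C\|\zeta\|_{C^2}\int_{\Omega_F}|x|^2|r|\le C\sqrt T\,S\,\|\zeta\|_{C^2}.$$
We apply this to each occurrence of $r$ in (\ref{W}), noting that $U_\phi$ and $\dv\phi$ are $O(|k||b|)$ in $C^2$. We also replace $\rho$ by $m\sum_\ell\delta_\ell$, which costs $O(\sqrt T)|k||b|$ in $U_\phi(0)$ and $O(\sqrt T)|k|^2|b|^2$ in the double integral. Using Lemma \ref{lem_inv}, we find
$$T\cH_k(\sigma)=S^2+{\mathcal B}_k(\alpha,mb)+O(\sqrt T)\big(S^2+|\alpha|^2+|k|^2|b|^2\big).$$
For small $T$, this is at least $c(S^2+|k|^2|b|^2)$. Since $\|\sigma\|\le C(T)(S+|b|)$, this gives (S2). For $k=0$ it gives (S1). \qed

\noindent{\bf Proof of Proposition \ref{prop_ex}:} Every point is within distance $1/\sqrt2<\frac34$ of $F_0\Z^3$. So $W_{F_0}(y)\ge1+{\rm dist}(F_0y,F_0\Z^3)^2$, while $W_{F_0}(0)=1$. This is the first assumption of Lemma \ref{lem_lowT}.

Let $\ell_0=0,\ell_1,\ell_2,\ell_3$ be the vertices of the tetrahedron, $s_i=\ell_i\cdot b$ and $\zeta_i=e^{ik\cdot\ell_i}$. As $w(1)=w'(1)=0$, we have
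$${\mathcal B}_k(\alpha,b)\ge|\alpha|^2+\frac12w''(1)\sum_{i<j}|s_i-s_j|^2|\zeta_i-\zeta_j|^2 .$$
For arbitrary complex $s_i,\zeta_i$, the sum vanishes only if all the $s_i$ agree or all the $\zeta_i$ agree. Indeed, if it vanishes and the $s_i$ do not all agree, any two indices either have different values of $s$, or both differ in $s$ from a third one. By homogeneity and compactness, the sum is at least $c\sum|s_i-s_0|^2\sum|\zeta_i-\zeta_0|^2\ge c'|b|^2|k|^2$. \qed

\section{Properties of the linearized kinetic operator}
\label{sec_lin}

\subsection{Preliminaries}

For $a>0$, we let $|g|_0=\|e^{a|v|^2}g\|_{L^2_v}$ and $|g|_\pm=|\langle v\rangle^{\pm1/2}g|_0$. For functions on a torus times $\R^3$, we set
$$\|g\|_s^2=\sum_{|\alpha|\le s}\int|\partial_{x,v}^\alpha g|_0^2\,dx,\qquad \|g\|_{s,\pm}^2=\sum_{|\alpha|\le s}\int|\partial_{x,v}^\alpha g|_\pm^2\,dx,$$
and we call ${\mathbb H}^s$ and ${\mathbb H}^s_\pm$ the corresponding spaces.

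Let $\cM=\rho M_{u,T}$. We recall the following facts \cite{Grad,CIP}. The operator $Q(\cM,g)+Q(g,\cM)=-\nu g+Kg$ is symmetric and nonpositive in $L^2(\cM^{-1}dv)$, with null-space $\cM\,{\rm Span}\{1,v,|v|^2\}$. The function $\nu=2\pi\int|v-v_*|\cM(v_*)dv_*$ satisfies $\nu\ge\nu_0\langle v\rangle$, and all its derivatives are $O(\langle v\rangle)$. With $e=(v-v_*)/|v-v_*|$ and an absolute constant $c_1$, the kernel of $K$ is
$$\frac{c_1\rho}{\sqrt T\,|v-v_*|}\,e^{-((v-u)\cdot e)^2/2T}-2\pi|v-v_*|\,\cM(v).$$

\begin{lemma}
(i) If $a<1/2T$, then $K$ is compact for $|\cdot|_0$. It depends smoothly on $(\rho,u,T)$ in operator norm, and $[\nabla_v,K]=-\nabla_uK$.

\noindent (ii) We have $|Q(f,g)|_-\le C(|f|_+|g|_0+|f|_0|g|_+)$.
\label{lem_K}
\end{lemma}

\pf (i) Put $p=v\cdot e$ and $q=v_*\cdot e$, so that $|v|^2-|v_*|^2=p^2-q^2$. After conjugation by the weight, the second part of the kernel is Hilbert--Schmidt. The first part and its derivatives in the parameters are bounded by $C|v-v_*|^{-1}e^{-\gamma(p^2+q^2)}$, with $\gamma>0$. This bound is symmetric, and polar coordinates about $v$ show that its integral in $v_*$ is $O(\langle v\rangle^{-1})$. By Schur's test, $K$ is a norm limit of operators with bounded, compactly supported kernels. The commutator formula expresses Galilean invariance.

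(ii) Test against a third function. In the gain term, use $|v|^2=|v'|^2+|v_*'|^2-|v_*|^2$, the Cauchy--Schwarz inequality and the invariance of the collision measure under $(v,v_*)\mapsto(v',v'_*)$. The loss term is immediate. \qed

By (i), for every $\lambda>0$ there are finitely many $e_l\in C_c^\infty(\R^3)$ and a radius $v_0$ such that
\begin{equation}
|Kg|_0\le\lambda|g|_0+C\sum_l\Big|\int g\,e_l\,dv\Big|,\qquad |{\bf 1}_{|v|>v_0}Kg|_0\le\lambda|g|_0 ,
\label{finrank}
\end{equation}
uniformly on compact sets of parameters.

We shall also use the averaging lemma of DiPerna and Lions \cite{DL}. If $(\partial_t+v\cdot\nabla)h=h_0+\dv_vh_1$ for $t\in\R$, and $e\in C_c^\infty(\R^3)$, then
\begin{equation}
\Big\|\int h\,e\,dv\Big\|_{L^2_tH^{1/4}_x}\le C_e\big(\|h\|+\|h_0\|+\|h_1\|\big),
\label{avg}
\end{equation}
with $L^2_{t,x,v}$ norms on the right. Its proof is a pointwise estimate in Fourier variables, so it holds on every flat torus with the same constant.

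\subsection{Propagation of regularity}

\begin{lemma}
Let $(\rho,u,T,E)(t,x)$ and their $x$-derivatives up to order $s$ be bounded by $B$, with $\rho,T\ge1/B$. There is $\kappa_*(s,B)$ with the following property. Let $\kappa\ge\kappa_*$, $0<a<1/(2\sup T)$ and $\vartheta\in[0,1]$, and let $g\in C([0,t_1];{\mathbb H}^s)\cap L^2(0,t_1;{\mathbb H}^s_+)$ solve
$$\partial_tg+v\cdot\nabla g+E\cdot\nabla_vg+\kappa\nu g=\vartheta\kappa Kg+S .$$
Then, with $C$ independent of $t_1$, of $\vartheta$ and of the torus,
$$\sup_t\|g\|_s^2+\int_0^{t_1}\|g\|_{s,+}^2\le C\Big(\|g(0)\|_s^2+\int_0^{t_1}\big(\|g\|_0^2+\|S\|_{s,-}^2\big)\Big).$$
\label{lem_reg}
\end{lemma}

\pf Let $y_j$ be the left-hand side with $s$ replaced by $j$, let $y_{-1}=0$, and let $D$ be the bracket on the right. We apply $\partial^\alpha$, $|\alpha|\le j$, and multiply by $e^{2a|v|^2}\partial^\alpha g$ (the energy identity is justified by mollification). The commutators with the transport terms and the action of $E\cdot\nabla_v$ on the weight contribute at most $C_0\|g\|_{j,+}^2$. Since $a<B/2$, $C_0$ depends only on $s$ and $B$. The commutators with $\nu$ and $K$ contribute at most $C\|g\|_{j-1,+}\|g\|_{j,+}$. We take $\kappa_*=2C_0/\nu_0$ and use (\ref{finrank}) with $\lambda=\nu_0/8$. This gives
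$$y_j\le C\Big(D+y_{j-1}+\sum_{|\alpha|\le j}\sum_l\int_0^{t_1}\|q_{\alpha l}\|^2\Big),\qquad q_{\alpha l}=\int\partial^\alpha g\;e_l\,dv .$$
For $j=0$, the sum is at most $CD$. For $j\ge1$, a term with $|\alpha|<j$ or with a $v$-derivative is at most $Cy_{j-1}$, after an integration by parts in the second case.

For the other terms, we have $\|q_{\alpha l}\|^2_{L^2_tH^{-1}_x}\le Cy_{j-1}$. Let $\zeta(t)$ vanish at $0$ and $t_1$, equal $1$ on $[\theta,t_1-\theta]$ and satisfy $|\zeta'|\le2/\theta$ (take $\zeta=0$ if $t_1\le2\theta$). Applying (\ref{avg}) to $\zeta\,\partial^\alpha g$, we get $\|\zeta q_{\alpha l}\|^2_{L^2_tH^{1/4}_x}\le C_\theta(y_j+D)$. By interpolation, for any $\lambda'>0$,
$$\int_0^{t_1}\|q_{\alpha l}\|^2\le C\theta\,y_j+\lambda'C_\theta(y_j+D)+C_{\lambda'}\,y_{j-1}.$$
Choosing $\theta$ and then $\lambda'$ small, we obtain $y_j\le C(D+y_{j-1})$. The lemma follows by induction. \qed

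\subsection{The cell problem}

On $(\R^3/F\Z^3)\times\R^3$, with $V=W*\rho_z$, the linearization of (\ref{VB}) about $f_z=\rho_zM_{0,T}$ is
$$\cL_zg=v\cdot\nabla g-\nabla V\cdot\nabla_vg-\nabla V_g\cdot\nabla_vf_z+\kappa(\nu-K)g .$$

\begin{lemma}
Let $z$ lie in a compact subset of ${\mathcal O}$, let $s\ge1$ and $1/4T\le a<1/2T$, and let $\kappa$ exceed a threshold depending only on $s$ and on the compact set. For $S\in{\mathbb H}^s_-$, the equation $\cL_zg=S$ has a solution in ${\mathbb H}^s_+$ if and only if
\begin{equation}
\iint S\,\big(1,\ v,\ \log f_z\big)\,dv\,dx=0 .
\label{solv}
\end{equation}
The null-space of $\cL_z$ is spanned by $\partial_mf_z$, $\partial_Tf_z$ and the three $\partial_{x_j}f_z$.
\label{lem_cell}
\end{lemma}

\pf Let $\cL^\vartheta$ be the operator obtained by multiplying the terms containing $K$ and $V_g$ by $\vartheta\in[0,1]$. These operators have a common domain $\{g\in{\mathbb H}^s_+:\ \cL^0g\in{\mathbb H}^s_-\}$. We apply Lemma \ref{lem_reg} to a time-independent $g$ and let $t_1\to\infty$. Since $\|\nabla V_g\cdot\nabla_vf_z\|_s\le C\|g\|_0$, we obtain
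\begin{equation}
\|g\|_{s,+}\le C\big(\|\cL^\vartheta g\|_{s,-}+\|g\|_0\big).
\label{apriori}
\end{equation}
The embedding ${\mathbb H}^s_+\subset{\mathbb H}^0$ is compact. So each $\cL^\vartheta$ has closed range and a finite-dimensional null-space, and its index does not depend on $\vartheta$ \cite{Kato}.

The operator $\cL^0$ is injective, by the energy identity. For $S\in C_c^\infty$, integration along the characteristics solves $\cL^0g=S$. The solution has compact support, by conservation of $|v|^2/2+V$. It is of class $C^s$ once $\kappa\nu_0$ exceeds the growth rate of $s$ derivatives of the flow. Hence $\cL^0$ is onto, and $\cL_z$ has index zero.

The conservation of mass, momentum and energy shows that the five conditions (\ref{solv}) are necessary. For the momentum, we use $\int(\rho_g\nabla V+\rho_z\nabla V_g)=0$.

It remains to show that the null-space has dimension at most five. Let $\cL_zg=0$ and $\tilde g=g+\beta V_gf_z$. Then $(v\cdot\nabla-\nabla V\cdot\nabla_v)\tilde g+\kappa(\nu-K)\tilde g=0$. Since $a\ge1/4T$, we may multiply by $\tilde g/f_z$ and integrate. This gives $\tilde g/f_z=\alpha(x)+b(x)\cdot v+\gamma(x)|v|^2/2$, and this function is annihilated by $v\cdot\nabla-\nabla V\cdot\nabla_v$. Identifying powers of $v$, we find
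$$\nabla\gamma=0,\qquad \nabla b+(\nabla b)^\top=0,\qquad \nabla\alpha=\gamma\nabla V,\qquad b\cdot\nabla V=0 .$$
The periodic field $b$ is thus constant, and it vanishes by (S1). So $\tilde g$ lies in a space of dimension two. If $\tilde g=0$, then $g=-\beta V_gf_z$ is determined by $\rho_g$, and $\rho_g/\rho_z+\beta W*\rho_g=0$. By (S1), such $g$ form a space of dimension three. Finally, the five listed functions are independent elements of the null-space. \qed

We normalize the solution by making it orthogonal to the null-space in unweighted $L^2$. It then depends neither on $s$ nor on $a$. In the variable $y=Ax$, it satisfies $\|g\|_{s,+}\le C\|S\|_{s,-}$ locally uniformly in $z$. Otherwise, (\ref{apriori}) and compactness would produce a nonzero element of some null-space which is orthogonal to that null-space. The $z$-derivatives of $\cL_z$ map ${\mathbb H}^{s+1}_+$ into ${\mathbb H}^s_-$. Taking difference quotients, we see that $g$ is differentiable with respect to parameters, with the loss of one derivative in $(y,v)$ for each differentiation.

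\section{The two-scale Hilbert expansion}
\label{sec_exp}

\subsection{Form of the expansion}

Let $Z$ be a motion, not necessarily a solution. Then $\nabla_X\Phi=A$ and $\partial_\tau\Phi=-Au$. To a profile $\ff(\tau,X,y,v)$, $y\in\T^3$, we associate the function
\begin{equation}
f(t,x,v)=\ff\big(\eps t,\eps x,\Phi(\eps t,\eps x)/\eps,v\big),
\label{ansatz}
\end{equation}
which is well defined on $\T_\eps$. Its residual in (\ref{VB}) has the profile
$${\mathcal P}_\eps^Z(\ff)=A(v-u)\cdot\nabla_y\ff+\eps(\partial_\tau+v\cdot\nabla_X)\ff-{\mathcal G}_\eps[\rho_\ff]\cdot\nabla_v\ff-\kappa Q(\ff,\ff),$$
where, omitting $\tau$,
$${\mathcal G}_\eps[\varrho](X,y)=\int\nabla W(\xi)\,\varrho\Big(X-\eps\xi,\ y+\frac{\Phi(X-\eps\xi)-\Phi(X)}\eps\Big)d\xi .$$
This expression extends smoothly to $\eps=0$. The local equilibrium $\ff_0[Z]=P(z;y)M_{u,T}(v)$ satisfies ${\mathcal P}_0^Z(\ff_0[Z])=0$. Therefore
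\begin{equation}
{\mathcal P}_\eps^Z\big(\ff_0[Z]+\eps{\mathfrak h}\big)=\eps\big({\mathcal S}[Z]+\cL[Z]{\mathfrak h}\big)+O(\eps^2),
\label{Pexp}
\end{equation}
where $\cL[Z]$ is $\cL_z$ written in the variables $(y,v-u)$, and
$${\mathcal S}[Z]=(\partial_\tau+v\cdot\nabla_X)\ff_0-{\mathcal G}'\cdot\nabla_v\ff_0,\qquad {\mathcal G}'=\partial_\eps{\mathcal G}_\eps[P]\big|_{\eps=0}.$$
Conditions (\ref{solv}) read $\Pi[Z]S=0$, with $\Pi[Z]S=\iint S\,(1,v,-1-\log\ff_0)\,dv\,dy$.

Three tasks remain:
\begin{enumerate}
\item Identify the condition $\Pi\,{\mathcal S}=0$ with system (\ref{TE}).
\item Correct both the motion and the profile, so that the residual is $O(\eps^7)$.
\item Show that an exact solution stays close to the resulting approximation.
\end{enumerate}

\subsection{The solvability conditions}

\begin{lemma}
For every motion $Z$, with the right-hand side computed in the variables $(\tau,Y)$,
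$$\Pi[Z]\,{\mathcal S}[Z]=\frac1{\det F}\Big(\partial_\tau m,\ \ \partial_\tau(m\partial_\tau\chi)-\dv_Y\partial_F\Psi,\ \ \partial_\tau\eta\Big).$$
\label{lem_solv}
\end{lemma}

\pf Let $\bar\eta=\eta/\det F$. The force term contributes to neither the first nor the last component. By Lemma \ref{lem_coef} (i), these are $\partial_\tau\bar\rho+\dv_X(\bar\rho u)$ and $\partial_\tau\bar\eta+\dv_X(\bar\eta u)$. The middle component is
$$\partial_\tau(\bar\rho u)+\dv_X(\bar\rho u\otimes u+\bar\rho T\,{\rm Id})+\int P\,{\mathcal G}'dy .$$
Writing $P(X,y)$ for $P(z(\tau,X);y)$, we set
$$C_\eps(X,\xi)=\int_{\T^3}P(X,y)\,P\Big(X-\eps\xi,\ y+\frac{\Phi(X-\eps\xi)-\Phi(X)}\eps\Big)dy .$$
A translation in $y$ shows that $C_\eps(X,-\xi)=C_\eps(X+\eps\xi,\xi)$. Since $\nabla W$ is odd,
$$\int P\,{\mathcal G}_\eps[P]\,dy=\frac12\int\nabla W(\xi)\big(C_\eps(X,\xi)-C_\eps(X+\eps\xi,\xi)\big)d\xi .$$
Differentiating at $\eps=0$ and using (\ref{stress}), we get $\int P{\mathcal G}'dy=-\dv_X(\Sigma+\bar\rho T\,{\rm Id})$. We conclude with the transport formula and Piola's identity $\dv_X\Sigma=(\det F)^{-1}\dv_Y\partial_F\Psi$. \qed

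\subsection{Construction of the correctors}

From now on, $Z$ is the solution of Theorem \ref{thm} and $T_+=\max T$. We say that a profile belongs to ${\mathcal C}^N$ if its derivatives of order at most $N$, in all variables, are continuous and bounded by $C_\lambda\exp(-(1-\lambda)|v|^2/2T(\tau,X))$ for every $\lambda>0$. This class is preserved by $Q$, by multiplication by polynomials in $v$ and by the shift $v\mapsto v-u$.

We apply Lemma \ref{lem_cell} and the remarks which follow it near each point $(\tau,X)$, with $a$ arbitrarily close to $1/2T$. The threshold on $\kappa$ does not depend on $a$. Together with Sobolev's embedding, this shows that if $S\in{\mathcal C}^{N+6}$ and $\Pi S=0$, then $\cL[Z]{\mathfrak h}=S$ has a solution in ${\mathcal C}^N$, provided $\kappa$ exceeds a threshold depending on $N$ and ${\mathcal Z}$.

\begin{proposition}
If $\kappa_0$ is large enough, there are periodic $Z_k=(\chi_k,m_k,T_k)$ of class $C^{10}$, $1\le k\le5$, and profiles $\ff_k\in{\mathcal C}^{10}$, $1\le k\le6$, such that $Z_k=0$ and $\partial_\tau\chi_k=0$ at $\tau=0$, and such that
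$$Z^\eps=Z+\sum\eps^kZ_k,\qquad \ff^\eps=\ff_0[Z^\eps]+\sum\eps^k\ff_k$$
satisfy $|\partial^\alpha{\mathcal P}_\eps^{Z^\eps}(\ff^\eps)|\le C\eps^7e^{-|v|^2/3T_+}$ for $|\alpha|\le6$.
\label{prop_app}
\end{proposition}

\pf By Lemma \ref{lem_solv}, we can solve $\cL[Z]\ff_1=-{\mathcal S}[Z]$. The residual is then $O(\eps^2)$. Suppose that it equals $\eps^{k+1}S+O(\eps^{k+2})$, with $k\ge1$. We add $\eps^kZ_k$ to the motion and $\eps^{k+1}\ff_{k+1}$ to the correctors. By (\ref{Pexp}), the coefficient of $\eps^{k+1}$ becomes
\begin{equation}
S+D_Z\big({\mathcal S}[Z]+\cL[Z]\ff_1\big)Z_k+\cL[Z]\ff_{k+1}.
\label{step}
\end{equation}
The expression ${\mathcal S}+\cL\ff_1$ vanishes at $Z$, and $\Pi\cL=0$ for every motion. Hence $\Pi$ applied to the middle term gives $D_Z(\Pi{\mathcal S})Z_k$. By Lemma \ref{lem_solv}, we can choose $\ff_{k+1}$ so that (\ref{step}) vanishes as soon as $Z_k$ solves the linearization of (\ref{TE}) with a known source.

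We solve this system with zero initial data. Its first and last equations give $m_k$ and the variation of $\eta$ by integration in time. As $\partial_T\eta>0$, they express $T_k$ in terms of $\nabla_Y\chi_k$ and of known functions. We are left with
$$\partial_\tau(m\,\partial_\tau\chi_k)=\dv_Y({\mathbb A}\nabla_Y\chi_k)+\mbox{known terms},\qquad {\mathbb A}=\partial_F^2\Psi+\frac{\partial_F\eta\otimes\partial_F\eta}{\partial_T\eta}.$$
The tensor ${\mathbb A}$ is smooth and symmetric, and it is strongly elliptic by Lemma \ref{lem_coef}. G\aa rding's inequality and the energy method solve this linear hyperbolic system on $[0,\tau_*]$, with a bounded loss of derivatives \cite{HKM}.

There are five steps, and each of them, as well as the final Taylor expansion in $\eps$, uses a bounded number of derivatives. So the cell problem is only needed up to some absolute order $N$, which fixes $\kappa_0$. \qed

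\section{Estimate of the remainder}
\label{sec_rem}

\subsection{The equation for the remainder}

Let $f^a$ be the function (\ref{ansatz}) built from $Z^\eps$ and $\ff^\eps$. Let $\cR$ be its residual in (\ref{VB}), and let $\rho^a$ and $V^a$ be its density and potential. In this section, $\Phi,z,u,T$ refer to $Z^\eps$ and are evaluated at $(\eps t,\eps x)$. We put
$$\rho=P(z;\Phi/\eps),\quad V=W*\rho,\quad \cM=\rho M_{u,T},\quad \hat v=v-u,\quad D_t=\partial_t+u\cdot\nabla .$$
Then $f^a=\cM+\eps f^1$. The functions $f^1$ and $\eps^{-7}\cR$ and their derivatives up to order six are $O(e^{-|v|^2/3T_+})$. Since $D_t\Phi=0$ and $\rho_z$ solves (\ref{KM}), we have
\begin{equation}
\nabla_{t,x}u,\quad \nabla_{t,x}T,\quad D_t\rho,\quad \nabla\rho+\beta\rho\nabla V,\quad V^a-V\ =\ O(\eps),
\label{slow}
\end{equation}
and the same holds for their first two $x$-derivatives.

We fix $a=1/8T_+$. For small $\eps$, the functions $\rho,u,T$ and $-\nabla V^a$ satisfy the assumptions of Lemma \ref{lem_reg} with $s=5$ and a bound $B$ depending only on ${\mathcal Z}$. We take $\kappa_0\ge\kappa_*(5,B+1)$. All constants below are independent of $\eps$.

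With $\cT=\partial_t+v\cdot\nabla-\nabla V^a\cdot\nabla_v$, let
$$\LL R=\cT R-\nabla V_R\cdot\nabla_vf^a-\kappa Q(f^a,R)-\kappa Q(R,f^a).$$
Then $f^a+R$ solves (\ref{VB}) if and only if
\begin{equation}
\LL R=-\cR+\nabla V_R\cdot\nabla_vR+\kappa Q(R,R).
\label{eqR}
\end{equation}
The next proposition is the heart of the proof. It states that perturbations grow at most like a power of $1/\eps$ during the macroscopic time.

\begin{proposition}
Let $t_1\le\tau_*/\eps$, and let $R\in C([0,t_1];{\mathbb H}^0)\cap L^2(0,t_1;{\mathbb H}^0_+)$ solve $\LL R=S$. For small $\eps$,
$$\sup_t\|R\|_0^2\le C\eps^{-3}\Big(\|R(0)\|_0^2+\int_0^{t_1}\|S\|_{0,-}^2\Big).$$
\label{prop_lin}
\end{proposition}

\subsection{Two auxiliary lemmas}

The forms $\cH,\cW,\fa,\fm$ are now defined on $\T_\eps$, with the modulated functions $\rho$ and $\beta$.

\begin{lemma}
For small $\eps$, we have $\fa(\xi,\xi)\ge c\|\xi\|_{H^2}^2$. If $\fm(r,\phi;\cdot)=0$, then
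$$n(r,\phi)^2\le C\,\cH(r,\phi)+C\eps^2\|\phi\|^2 .$$
\label{lem_gard}
\end{lemma}

\pf On a ball of fixed radius, $\rho$ is within $O(\eps)$ in $C^1$ of a translate of some $\rho_z$. So (\ref{poinc}) still holds, and it gives the first claim.

Let $\lambda>0$ be small and $\eps\ll\lambda$. Take a partition of unity $\sum\theta_i^2=1$ subordinate to balls $B_i$ of radius $\lambda/\eps$ with bounded overlap, with $|\nabla^j\theta_i|\le C(\eps/\lambda)^j$. Let $(r_i,\phi_i)=\theta_i(r,\phi)$, $n=n(r,\phi)$, $n_i=n(r_i,\phi_i)$ and $\varkappa=(\eps/\lambda)(n+\|\phi\|)$. Moving $\theta_i$ across a derivative, or from $x$ to $x'$, gains a factor $\eps/\lambda$. Hence
\begin{equation}
\Big|\sum n_i^2-n^2\Big|+\Big|\sum\cH(r_i,\phi_i)-\cH(r,\phi)\Big|\le C(n\varkappa+\varkappa^2).
\label{loc1}
\end{equation}
For the same reason, writing $\fm(r_i,\phi_i;\xi)=\fm(r_i,\phi_i;\xi)-\fm(r,\phi;\theta_i\xi)$, we get
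\begin{equation}
\sum\|\fm(r_i,\phi_i;\cdot)\|_{H^{-2}}^2\le C\varkappa^2 .
\label{loc2}
\end{equation}

Let $z_i=(F_i,m_i,T_i)$ be the value of $z$ at the center of $B_i$. On $2B_i$ we use the coordinate $\tilde x=F_i\Phi/\eps$. Then $\nabla\tilde x={\rm Id}+O(\lambda)$, $\nabla^2\tilde x=O(\eps)$, $T=T_i+O(\lambda)$, and $\rho(x)=\rho_{z_i}(\tilde x)+O(\lambda)$ in $C^1$. We regard $r_i$ and the components of $\phi_i$ as functions of $\tilde x\in\R^3$, and we replace the forms by those of the exact crystal $\rho_{z_i}$. These forms involve $\phi_i$ only through its derivatives and its differences over bounded distances. So $n_i^2$ and $\cH(r_i,\phi_i)$ change by $O(\lambda)n_i^2$. The norm of $\fm(r_i,\phi_i;\cdot)$, for which test functions supported in $2B_i$ suffice, changes by a bounded factor and by $O(\lambda)n_i$. Now (\ref{coer0}) gives
$$n_i^2\le C_1\cH(r_i,\phi_i)+C\|\fm(r_i,\phi_i;\cdot)\|^2_{H^{-2}}+C\lambda n_i^2 ,$$
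with the same $C_1$ for all $i$. We fix $\lambda$ so as to absorb the last term, sum over $i$, and use (\ref{loc1}) and (\ref{loc2}). \qed

For $h(t,x,v)$ and a displacement $\phi(t,x)$, we define
$$r=\int\sqrt\cM\,h\,dv,\qquad j=\int\hat v\sqrt\cM\,h\,dv,\qquad \psi=D_t\phi,$$
$$\mu=\dv\phi+\beta U_\phi+\frac12\big(\beta\,W*r+W*(\beta r)\big),\qquad \cN^2=\|h\|^2+[\phi,\phi]+\eps^2\|\phi\|^2 .$$
We have $\|\mu\|_{H^1}\le C\cN$ and $\cW((r,\phi),(q,0))=(q,\mu)$ for all $q$. Let $L=\cM^{-1/2}(\nu-K)\cM^{1/2}$, which is nonnegative on $L^2$.

\begin{lemma}
We have
$$\LL\big(\sqrt\cM h+\dv(\phi f^a)\big)=\sqrt\cM\,(\cT h+\kappa Lh)+\cM\Big(\frac{\dv(\rho\psi)}\rho+\hat v\cdot\nabla\mu\Big)+{\rm Err},$$
where ${\rm Err}$ is linear in the values of $(h,\phi,\psi)$ at the same time, and
$$\|{\rm Err}\|_{0,-}\le C\eps(\cN+\|\psi\|_{H^1}).$$
\label{lem_conj}
\end{lemma}

\pf By (\ref{slow}), $\cT\log\cM=O(\eps\langle v\rangle^3)$, and polynomial factors are absorbed by $\sqrt\cM\,e^{a|v|^2}$. With Lemma \ref{lem_K} (ii), this shows that, up to admissible errors,
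$$\LL(\sqrt\cM h)=\sqrt\cM(\cT h+\kappa Lh)+\beta\cM\,\hat v\cdot\nabla W*r .$$
Differentiating the equation of $f^a$ gives $\LL\,\partial_if^a=\partial_i\cR$. Let $U^a_\phi$ be $U_\phi$ with $\rho$ replaced by $\rho^a$, and let ${\mathcal D}=\partial_t+v\cdot\nabla$. We then have the exact formula
\begin{eqnarray*}
\LL\dv(\phi f^a)&=&\phi\cdot\nabla\cR+(\dv\phi)\big(\cR-\kappa Q(f^a,f^a)\big)+({\mathcal D}\dv\phi)f^a\\
&&+\,({\mathcal D}\phi_i)\,\partial_if^a-\big(\nabla U^a_\phi+\partial_iV^a\,\nabla\phi_i\big)\cdot\nabla_vf^a .
\end{eqnarray*}
The first two terms are errors, since $\cR=O(\eps^7)$ and $Q(f^a,f^a)=O(\eps)$. Next, ${\mathcal D}\phi_i=\psi_i+\hat v\cdot\nabla\phi_i$ and ${\mathcal D}\dv\phi=\dv\psi+\hat v\cdot\nabla\dv\phi+O(\eps|\nabla\phi|)$. Up to $O(\eps)$, we also have
$$\partial_if^a=\frac{\partial_i\rho}\rho\,\cM=-\beta\,\partial_iV\,\cM,\qquad \nabla_vf^a=-\beta\,\hat v\,\cM .$$
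The two terms $\pm\beta\,\partial_iV\,(\hat v\cdot\nabla\phi_i)\,\cM$ cancel. What remains is
$$\cM\big(\dv(\rho\psi)/\rho+\hat v\cdot\nabla\dv\phi+\beta\,\hat v\cdot\nabla U_\phi\big).$$
Moving $\beta$ across $\nabla$ and across the convolution costs $O(\eps)$. \qed

\subsection{Proof of Proposition \ref{prop_lin}}

(i) {\em Decomposition.} We choose $v_0$ as in (\ref{finrank}) with $\lambda=\nu_0/8$. We write $\LL G=\LL_0G-\sqrt\cM\,{\mathcal K}G$, where
\begin{eqnarray*}
\sqrt\cM\,{\mathcal K}G&=&\kappa{\bf 1}_{|v|\le v_0}KG+\nabla V_G\cdot\nabla_v\cM,\\
\LL_0G&=&\cT G+\kappa\nu G-\kappa{\bf 1}_{|v|>v_0}KG\\
&&-\,\eps\big(\nabla V_G\cdot\nabla_vf^1+\kappa Q(f^1,G)+\kappa Q(G,f^1)\big).
\end{eqnarray*}
Note that $\|{\mathcal K}G\|\le C\|G\|_0$. We consider the system
\begin{eqnarray}
&&\cT h+\kappa Lh+\sqrt\cM\big(\dv(\rho\psi)/\rho+\hat v\cdot\nabla\mu\big)={\mathcal K}G,\qquad h(0)=0,\label{eqh}\\
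&&D_t\phi=\psi,\qquad \phi(0)=0,\label{eqphi}\\
&&\LL_0G=S-{\rm Err},\qquad G(0)=R(0).\label{eqG}
\end{eqnarray}
By Lemma \ref{lem_conj}, for any choice of $\psi$, the function $\sqrt\cM h+\dv(\phi f^a)+G$ solves the same Cauchy problem as $R$. It is thus equal to $R$, since the energy estimate in ${\mathbb H}^0$ gives uniqueness for fixed $\eps$.

(ii) {\em Choice of $\psi$.} Multiplying (\ref{eqh}) by $\sqrt\cM$ and integrating in $v$, we get
\begin{equation}
D_tr=-\dv j-\dv(\rho\psi)+{\mathfrak e},\qquad \|{\mathfrak e}\|\le C\eps\|h\|+C\|G\|_0 ,
\label{mass}
\end{equation}
where ${\mathfrak e}=-r\dv u+\int(h\,\cT\sqrt\cM+\sqrt\cM\,{\mathcal K}G)\,dv$ does not involve $\psi$. For a test field with $D_t\xi=0$, (\ref{eqphi}) and (\ref{mass}) give
$$\frac d{dt}\,\fm(r,\phi;\xi)=-\fa(\psi,\xi)+{\mathfrak b}(\xi).$$
The linear form ${\mathfrak b}$ is the sum of $(j,\nabla\dv(\rho\xi))+({\mathfrak e},\dv(\rho\xi))$ and of terms which come from $\dv u$, $D_t\rho$ and $[D_t,\nabla]$. It does not involve $\psi$, and $|{\mathfrak b}(\xi)|\le C(\cN+\|G\|_0)\|\xi\|_{H^2}$. We define $\psi$ by $\fa(\psi,\cdot)={\mathfrak b}$, using Lemma \ref{lem_gard} and the Lax--Milgram theorem. Then
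\begin{equation}
\|\psi\|_{H^2}\le C(\cN+\|G\|_0),\qquad \fm(r,\phi;\cdot)=0\quad\mbox{for all }t .
\label{gauge}
\end{equation}

With this choice, (\ref{eqh})--(\ref{eqG}) consists of the transport operators $\cT+\kappa\nu$, $D_t$, $\cT+\kappa\nu$ and of perturbations. These are bounded from $L^2\times H^2\times{\mathbb H}^0$ to $L^2\times H^2\times{\mathbb H}^0_-$, except for the $Q$ terms in $\LL_0$, which have norm $O(\eps)$ from ${\mathbb H}^0_+$ to ${\mathbb H}^0_-$. So the system is solved by iteration in the energy space.

(iii) {\em The energy identity.} Let ${\mathcal E}=\|h\|^2+\cW(r,\phi)$. From (\ref{eqh}) and $L\ge0$,
$$\frac12\frac d{dt}\|h\|^2\le-\Big(r,\frac{\dv(\rho\psi)}\rho\Big)-(j,\nabla\mu)+C\cN\|G\|_0 .$$
We differentiate (\ref{W}) along the flow of $u$, in both $x$ and $x'$. The derivatives of $\rho$ and $\beta$, the Jacobians and the commutator $[D_t,\nabla]$ are $O(\eps)$ by (\ref{slow}). So are the derivatives of the kernels, because $u(x)-u(x')=O(\eps)$ on their support. As $\phi$ only enters through $\nabla\phi$ and $\delta\phi$, all these terms are $O(\eps\cN^2)$. Using (\ref{mass}), we obtain
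\begin{eqnarray*}
\frac12\frac d{dt}\cW(r,\phi)&=&\cW\big((r,\phi),(D_tr,\psi)\big)+O(\eps\cN^2)\\
&=&(j,\nabla\mu)+({\mathfrak e},\mu)+\cW\big((r,\phi),(-\dv(\rho\psi),\psi)\big)+O(\eps\cN^2).
\end{eqnarray*}
This is legitimate since $D_tr\in H^{-1}$ and $\mu\in H^1$. In the sum of the two relations, the terms containing $j$ cancel. The terms containing $\psi$ add up to $\cH((r,\phi),(-\dv(\rho\psi),\psi))$, which is $O(\eps)\cN\|\psi\|_{H^1}$ by Lemma \ref{lem_inv}. With (\ref{gauge}), we find
\begin{equation}
\frac{d{\mathcal E}}{dt}\le C\eps\cN^2+C\cN\|G\|_0\le C\eps\cN^2+C\eps^{-1}\|G\|_0^2 .
\label{dE}
\end{equation}

(iv) {\em Conclusion.} In (\ref{eqG}), the damping $\kappa\nu$ dominates the other terms, by the choice of $\kappa_0$ and $v_0$. With Lemma \ref{lem_conj} and (\ref{gauge}), this gives, for small $\eps$,
\begin{equation}
\frac d{dt}\|G\|_0^2+c\|G\|_{0,+}^2\le C\|S\|_{0,-}^2+C\eps^2\cN^2 .
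\label{dG}
\end{equation}
Also, by (\ref{eqphi}) and (\ref{gauge}), $\frac d{dt}\,\eps^2\|\phi\|^2\le C\eps(\cN^2+\|G\|_0^2)$. Let
$${\mathcal Y}={\mathcal E}+\Lambda\eps^2\|\phi\|^2+\Lambda'\eps^{-1}\|G\|_0^2 .$$
We have ${\mathcal E}=\|h-r\sqrt\cM/\rho\|^2+\cH(r,\phi)$. By (\ref{gauge}) and Lemma \ref{lem_gard}, we can fix $\Lambda$ so that ${\mathcal E}+\Lambda\eps^2\|\phi\|^2\ge c\,\cN^2$. We then fix $\Lambda'$ so that the dissipation in (\ref{dG}) absorbs the last term of (\ref{dE}). Thus
$${\mathcal Y}'\le C\eps\,{\mathcal Y}+C\eps^{-1}\|S\|_{0,-}^2,\qquad {\mathcal Y}(0)=\Lambda'\eps^{-1}\|R(0)\|_0^2 .$$
Since $\eps t_1\le\tau_*$ and $\|R\|_0^2\le C(\|h\|^2+\|\phi\|_{H^1}^2+\|G\|_0^2)\le C\eps^{-2}{\mathcal Y}$, Gronwall's lemma ends the proof. \qed

\subsection{Proof of Theorem \ref{thm}}

(i) {\em The initial datum.} Let $\zeta(v)\in[0,1]$ be smooth, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$, and let $v_\eps^2=b\log(1/\eps)$. We take
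$$f^\eps(0)=\cM(0)+\eps\,\zeta(v/v_\eps)\,f^1(0).$$
For a large fixed $b$, the difference $R(0)=f^\eps(0)-f^a(0)$ satisfies $\|R(0)\|_5\le\eps^5$. At time $0$, the motions $Z^\eps$ and $Z$ and their velocities agree. By the definition of ${\mathcal C}^N$, we thus have $|f^1(0)|\le C_\lambda e^{\lambda|v|^2}\cM(0)$ for every $\lambda>0$. With $\lambda=1/8b$, this is at most $C\eps^{-1/2}\cM(0)$ for $|v|\le2v_\eps$. Hence $f^\eps(0)\ge0$ for small $\eps$.

(ii) {\em Local solution.} By Lemma \ref{lem_K} (ii), Leibniz' rule and Sobolev's embedding in $x$, we have
$$\|Q(f,g)\|_{5,-}\le C(\|f\|_{5,+}\|g\|_5+\|f\|_5\|g\|_{5,+}).$$
Moreover, $K$ is bounded on ${\mathbb H}^5$, and $\nabla V_R$ is bounded in $H^5\cap W^{5,\infty}$ by $C\|R\|_0$. With these bounds, the usual iteration applies (see e.g.\ Ref.~\cite{Guo}). It freezes the force, the collision frequency and the gain term at the previous iterate, and so preserves nonnegativity. It gives a solution $f^\eps=f^a+R\ge0$ with $R\in C({\mathbb H}^5)\cap L^2({\mathbb H}^5_+)$, which can be continued as long as $\|R\|_5$ stays below a small constant independent of $\eps$.

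(iii) {\em Continuation.} Let $y(t_1)=\sup_{t\le t_1}\|R\|_5^2+\int_0^{t_1}\|R\|_{5,+}^2$, and assume that $y\le\eps^5$ with $t_1\le\tau_*/\eps$. The torus has volume $O(\eps^{-3})$, so $\int_0^{t_1}\|\cR\|_5^2\le C\eps^{10}$. Proposition \ref{prop_lin}, applied to (\ref{eqR}), gives
$$\int_0^{t_1}\|R\|_0^2\le C\eps^{-4}(\eps^{10}+y^2).$$
Next we apply Lemma \ref{lem_reg} with $E=-\nabla V^a-\nabla V_R$ and the source
$$-\cR+\nabla V_R\cdot\nabla_vf^a+\kappa Q(R,R)+\eps\kappa\big(Q(f^1,R)+Q(R,f^1)\big).$$
We obtain
$$y\le C\Big(\eps^{10}+y^2+\eps^2y+\int_0^{t_1}\|R\|_0^2\Big),$$
and therefore $y\le C\eps^6$. For small $\eps$, this improves the assumption $y\le\eps^5$. By continuity, the solution exists up to time $\tau_*/\eps$ and satisfies $\|R\|_5\le C\eps^3$.

(iv) {\em Convergence.} By Sobolev's embedding in $(x,v)$, the solution is classical and $|R|\le C\eps^3e^{-c|v|^2}$. Let $\Phi^\eps$ be the inverse of $\chi^\eps$, and let $\Phi$ again denote the inverse of $\chi$. Then $\Phi^\eps=\Phi+\eps\Phi_1+O(\eps^2)$, with $\Phi_1=-A\chi_1$. This gives (\ref{main}). The weak limits follow by averaging over $y$, since $\Psi+T\eta=\frac32mT+\frac12\int_{\Omega_F}\rho_z\,W*\rho_z$. \qed

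\section{Conclusion}

We have shown that, in a stable crystalline phase, the hydrodynamic limit of the hard sphere Vlasov--Boltzmann equation is nonlinear thermoelasticity, with the stored energy given by the mean-field free energy of the deformed crystal. The five conservation laws provide the solvability conditions of the expansion, while the position of the lattice is controlled through the gradient of a displacement. The result has three restrictions: the macroscopic solution is smooth, the kinetic data are well prepared, and $\kappa\ge\kappa_0$. The last one serves to make collisions dominate the stretching of phase space by the lattice potential, and we do not know whether it can be removed. It would also be of interest to reach the diffusive time scale, on which viscosity, heat conduction and the diffusion of vacancies \cite{MPP} should act at leading order.

\end{document}
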